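\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,hmargin=2.6cm,vmargin=3.1cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Outliers beyond the determinantal temperature]
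{Universality of Coulomb gas outliers beyond the determinantal temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weakly confined Coulomb gas places some of its particles, the \emph{outliers}, in regions that carry no background charge. At inverse temperature $\beta=2$ they are known to converge to a Bergman point process. We prove that the outliers have a universal limit for every $0<\beta\le2$.

In a simply connected region the limit is conformally invariant, and its intensity is $(4-\beta)/\beta$ times the Bergman density. In a finitely connected region it depends only on the conformal type and on the charges of the holes modulo one. Different regions are asymptotically independent. The background may be rough and may vary with the number of particles, provided it satisfies one Sobolev-type inequality. For $\beta\ge4$ and smooth backgrounds, we show that a simply connected region contains no outliers in the limit.
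\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Weakly confined Coulomb gases}
Fix $\beta>0$ and an atomless probability measure $\mu$ on $\C$ with a finite logarithmic moment, and put $U^\mu(z)=\int\log|z-w|\dd\mu(w)$. The weakly confined Coulomb gas, or jellium, has density proportional to
\begin{equation}\label{eq:planar}
\prod_{i<j}|z_i-z_j|^\beta\prod_{j=1}^N e^{-\beta\kappa_NU^\mu(z_j)},
\qquad N-1+\tfrac2\beta<\kappa_N\le N-1+\tfrac4\beta .
\end{equation}
The lower bound on $\kappa_N$ makes the density integrable (cf.\ \cite{CGJ}). Most particles follow $\mu$, but a component $\Omega$ of the complement of its support may retain a few at macroscopic distance from $\partial\Omega$.

For $\beta=2$ the gas is determinantal. Butez, Garc\'ia-Zelada, Nishry and Wennman \cite{BGNW} proved that its outliers then converge to a Bergman point process of $\Omega$, if $\mu$ is real-analytic near $\partial\Omega$. They asked whether there are limiting outlier processes at other temperatures, and whether their regularity assumptions can be relaxed. We answer both questions for $0<\beta\le2$.

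It is convenient to work on the Riemann sphere $\Ch$, with chordal distance $d$. A \emph{background} for $N$ particles is a positive measure $\sigma$ on $\Ch$ of mass $N-1+4/\beta$ whose atoms have mass less than $2/\beta$. The law $\PP_\sigma$ of the gas has density proportional to
\begin{equation}\label{eq:sphere}
\prod_{i<j}d(z_i,z_j)^\beta\prod_{j=1}^N\exp\Big(-\beta\int\log d(z_j,w)\dd\sigma(w)\Big)
\end{equation}
with respect to spherical area. The mass is chosen so that $\phi_*\PP_\sigma=\PP_{\phi_*\sigma}$ for every M\"obius map $\phi$. The gas \eqref{eq:planar} is the case $\sigma=\kappa_N\mu+(N-1+4/\beta-\kappa_N)\delta_\infty$.

\subsection{Universality and independence}
By a \emph{region} we mean a domain $\Omega\subset\Ch$ whose complement has finitely many components $T_1,\dots,T_l$, $l\ge1$, none of which is a point. We call these the \emph{holes}. Let $\omega$ be the harmonic measure of $\Omega$ at a fixed point.

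\begin{defn}[Screening]\label{def:screen}
A sequence of backgrounds $\sigma_N$ \emph{screens} $\Omega$ if $\sigma_N(\Omega)=0$ and there are numbers $\tau_N\to0$ such that
\[
\int u^2\dd\omega\le\tau_N\Big(\int|\nabla u|^2\dd A+\int u^2\dd\sigma_N\Big)
\qquad\text{for all real }u\in C^\infty(\Ch).
\]
\end{defn}

Suppose that $\sigma_N(\Omega)=0$ and $\sigma_N\ge c_N\mu$ with $c_N\to\infty$. Then $\sigma_N$ screens $\Omega$ whenever $\omega\ll\mu$, however rough $\partial\Omega$ is. It also does so if $\partial\Omega$ is smooth and, at each boundary curve, $\mu$ has a positive density with respect to arc length or to area on the outer side. This covers the admissible measures of \cite{BGNW}. Indeed, the trace map $H^1(\Ch)\to L^2(\omega)$ is compact, since $\omega(\D(z,r))\le Cr^{1/2}$ by Beurling's estimate. A failure of screening would therefore give a bounded sequence in $H^1$ which tends to zero in $L^2(\mu)$ and has a non-zero limit in $L^2(\omega)$. This is impossible in either case.

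Let $\Phi_N$ be the set of particles of $\PP_{\sigma_N}$ that lie in $\Omega$. Convergence in law refers to the vague topology on $\Omega$. We first state the simply connected case.

\begin{thm}[Simply connected regions]\label{thm:simple}
For each $0<\beta\le2$ there is a point process $\Pi_\beta$ on $\D$ with the following property. If $\sigma_N$ screens a simply connected region $\Omega$ and $\phi:\D\to\Omega$ is a conformal bijection, then
\[
\Phi_N\longrightarrow\phi(\Pi_\beta)\quad\text{in law}.
\]
The process $\Pi_\beta$ is invariant under the automorphisms of $\D$, and its intensity is
\begin{equation}\label{eq:intensity}
\frac{4-\beta}{\pi\beta}\,\frac1{(1-|z|^2)^2}.
\end{equation}
\end{thm}

By \cite{BGNW}, $\Pi_2$ is the Bergman process, that is, the zero set of the Gaussian analytic function of Peres and Vir\'ag \cite{PV}. The theorem applies to \eqref{eq:planar} for every $\kappa_N$ if $\Omega$ is bounded, and for $\kappa_N=N-1+4/\beta$ if $\infty\in\Omega$. When there are several holes, the limit is allowed to remember their fractional charges, and nothing else about the background.

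\begin{thm}[General regions]\label{thm:general}
Let $0<\beta\le2$, let $\Omega$ be a region, and let $\mathbf Q\in(\R/\Z)^l$ satisfy $\sum Q_i=4/\beta$ in $\R/\Z$. There is a point process $\Pi_{\beta,\Omega,\mathbf Q}$ such that
\[
\Phi_N\longrightarrow\Pi_{\beta,\Omega,\mathbf Q}\quad\text{in law}
\]
along every sequence of backgrounds which screens $\Omega$ and satisfies $\sigma_N(T_i)\to Q_i$ in $\R/\Z$ for all $i$. If $\phi:\Omega\to\Omega'$ is a conformal bijection and the holes are labelled correspondingly, then $\phi(\Pi_{\beta,\Omega,\mathbf Q})=\Pi_{\beta,\Omega',\mathbf Q}$ in law.
\end{thm}

\begin{thm}[Independence]\label{thm:indep}
If the hypotheses of Theorem~\ref{thm:general} hold for each of finitely many disjoint regions, then their outlier processes converge jointly to independent limits. The regions may share boundary points.
\end{thm}

\subsection{Low temperature}
The expression \eqref{eq:intensity} vanishes at $\beta=4$. From that value on, the outliers do disappear.

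\begin{thm}[Absence of outliers]\label{thm:none}
Let $\beta\ge4$, let $\Omega$ be a smooth Jordan domain, and let $\mu$ be a probability measure on $\Ch\setminus\Omega$ whose potential $\int\log d(\cdot,w)\dd\mu(w)$ is continuous. Assume that near $\partial\Omega$
\[
\dd\mu=u_1\dd s|_{\partial\Omega}+u_2\dd A|_{\Omega^c},
\]
where $u_1,u_2$ are smooth and one of them is strictly positive on $\partial\Omega$. For $\sigma_N=(N-1+4/\beta)\mu$ and every compact $K\subset\Omega$, we have $\E\,\#(\Phi_N\cap K)\to0$.
\end{thm}

\subsection{Description of the approach}
No correlation kernel is available, so we compare gases by deforming the background. The derivative of an expectation along a deformation is a covariance, which we express by a Helffer--Sj\"ostrand formula for $\db$ on configuration space. The interaction is pluriharmonic away from collisions, and for $\beta\le2$ collisions contribute no boundary term. As a result, the influence of a local observable is carried by a function $h$ of \emph{one} complex variable, which behaves like a subsolution of $\Delta h=\pi\beta\sigma h$.

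In an uncharged region this gives $h\lesssim y$ at depth $y$ from the boundary. That bound is exactly critical: it allows each dyadic layer near $\partial\Omega$ to have an influence of order one. The key step is a square-root cancellation between the layers (Lemma~\ref{lem:collar}(b)). Because of it, a background of hyperbolic density $\delta$ spread over $L$ layers changes the outliers by only $O(\delta\sqrt L)$, while it attenuates $h$ by $e^{-c\delta L}$. Taking $\delta=L^{-3/4}$, we can build an arbitrarily thick \emph{wall} of charge inside $\Omega$ at negligible cost. Behind the wall we then add particles, remove the original background, and change the conformal embedding. What remains does not depend on $\sigma_N$.

\subsection{Remarks and related work}
\subsubsection{Previous work}
At $\beta=2$, the results of \cite{BGNW} were preceded by those of Sinclair and Yattselev \cite{SY} for equilibrium measures, and of Butez and Garc\'ia-Zelada \cite{BG} for radial backgrounds. We know of no earlier published universality theorem for these outliers at $\beta\neq2$. Coulomb systems on the hyperbolic plane were studied by Jancovici and T\'ellez \cite{JT}, and a curvature correction proportional to $4-\beta$ is familiar from formal expansions such as \cite{ZW}.

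Our tools have several sources. The covariance formula combines the representation of Helffer and Sj\"ostrand \cite{HS} with H\"ormander's identity \cite{Ho}. Berman \cite{Be} exploited complex convexity of the gas for $\beta\le2$, and Chafa\"i \cite{Ch} used $\db$ and antisymmetry to prove a Poincar\'e inequality at $\beta=2$. Boursier and Lebl\'e \cite{BL} have recently announced a fluid phase for the one-component plasma. We have not been able to consult that work, and we claim no priority for the covariance formula itself. The passage to one variable is a diamagnetic argument, as used for anyons in \cite{LuS}, and the weighted estimates follow Agmon \cite{Ag}. Lemma~\ref{lem:density} is a version of Thoma's isotropic averaging \cite{Th}. The Ward identity and the transport argument are used as in \cite{AKM} and \cite{LS}.

\subsubsection{Further questions}
We expect Theorems~\ref{thm:simple}--\ref{thm:indep} to hold for all $\beta<4$, but we do not prove this. Our proof of Proposition~\ref{prop:esa} breaks down for $\beta>2$, and the range $2<\beta<4$ remains open. We also do not treat backgrounds with an atom in $\Omega$.

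\subsection{Notation}
We write $A$ for Lebesgue measure in the coordinate being used, $\cN(S)$ for the number of particles in $S$, and $\rho=\rho_1,\rho_2,\dots$ for the correlation functions. Norms in $L^2(\Ch)$ refer to spherical area. We put $\Cov(F,G)=\E[F\bar G]-\E F\,\E\bar G$ and $\gamma=\pi\beta$. Constants may always depend on $\beta$. From now on backgrounds may be signed, as long as \eqref{eq:sphere} is integrable.

\section{Density bounds and a covariance formula}

\subsection{An upper bound on the number of particles}
In this subsection $\beta>0$ is arbitrary.

\begin{lem}\label{lem:density}
Let $\mathcal D$ be a disk in a holomorphic chart and let $m\ge1$. Suppose that for every disk $B\subset\mathcal D$, of radius $R$ say,
\[
\frac1{R^2}\int_B\exp\Big(\beta\int_{\mathcal D}\log^+\frac R{|z-w|}\dd\sigma_+(w)\Big)\dd A(z)\le e^m.
\]
Then $\|\cN(\frac12\mathcal D)\|_{L^q}\le C(q+m)$ for all $q\ge1$, where $C=C(\beta)$.
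\end{lem}

\begin{proof}
We may take $\mathcal D=\D$ and $q$ an integer. An integral of log-subharmonic functions is log-subharmonic. Hence, with $U_+$ the potential of $\sigma_+|_{\D}$,
\[
\log\rho_q(w_1,\dots,w_q)-\beta\sum_{i<j}\log|w_i-w_j|+\beta\sum_jU_+(w_j)
\]
is subharmonic in each variable. For $z\in\D$ put $R=(1-|z|)/4$, $B_z=\D(z,R/25)$ and $B_z'=\D(z,2R)$. For $w_j\in B_z$, apply the sub-mean inequality over the disks $\D(w_j,R)$. Averaging increases each $\log|w_i-w_j|$ by at least $1$, and it increases $U_+(w_j)$ by at most $\int\log^+(R/|w_j-w|)\dd\sigma_+(w)$. Jensen's inequality and integration over $B_z^q$ give
\[
\E(\cN(B_z)-q)_+^q\le\int_{B_z^q}\rho_q\le e^{qm-\beta q(q-1)/2}\,\E\,\cN(B_z')^q .
\]
Each $B_z'$ is covered by a bounded number $C_0$ of disks $B_{z'}$. So the finite number $S=\sup_z\|\cN(B_z)\|_{L^q}$ satisfies $S\le q+C_0e^{m-\beta(q-1)/2}S$. Thus $S\le2q$ once $q\ge Cm$, and the lemma follows.
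\end{proof}

Where $\sigma=0$, the functions $\rho_q$ are plurisubharmonic. They are therefore bounded on compact sets, independently of $\sigma$ and of the number of particles. In particular $(\Phi_N)$ is tight, with locally bounded moments. In a conformal chart $\D\to\Omega$ we have $\rho(z)\le C(1-|z|^2)^{-2}$.

\subsection{The covariance formula}\label{ss:cov}
Until the end of Section~\ref{s:proofs} we assume $0<\beta\le2$. Call a background for $n$ particles \emph{regular} if it is the sum of an atom $a\delta_p$, $0\le a<2/\beta$, and a signed measure with bounded density that vanishes near $p$. Choose the coordinate so that $p=\infty$. We write $\sigma$ for the density too, and integrals against $\sigma$ omit the atom.

Let $P$ be the density of $\PP_\sigma$ on $\C^n$, let $\mathcal V=\prod_{i<j}(z_i-z_j)$, and let $Z=\{\mathcal V=0\}$. Consider the Hilbert space of permutation-invariant $(0,*)$-forms with coefficients in $L^2(P)$, the $\mathrm d\bar z_j$ being orthonormal. Define $D=\db+\db^*$ on the smooth forms with compact support in $\C^n\setminus Z$.

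\begin{prop}\label{prop:esa}
The operator $D$ is essentially self-adjoint.
\end{prop}

The proof is given in Appendix~\ref{app}. We write $D$ for the closure. Its domain consists of all square integrable invariant forms $\xi$ such that $D\xi$, computed off $Z$, is square integrable. The operator $D^2$ preserves degrees, because its quadratic form does so on the core.

The kernel of $D$ in degree zero consists of the constants. Indeed, if $u$ lies in it, then $u\mathcal V$ is holomorphic off $Z$ and locally square integrable, since $\beta\le2$. So $u\mathcal V$ is entire and antisymmetric, and $u$ is entire. As $z_1\to\infty$ we have $P\asymp|z_1|^{\beta a-4}$. This forces $u$ to be constant in $z_1$, and hence constant.

Put $\partial_j^Pu=P^{-1}\partial_j(Pu)$, so that $\db_j^*=-\partial_j^P$. Off $Z$ we have $[\partial_j^P,\db_k]=\frac\gamma2\sigma(z_j)1_{j=k}$. For $\alpha=\sum a_j\mathrm d\bar z_j$ and $\alpha'=\sum a_j'\mathrm d\bar z_j$, integration by parts gives
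\begin{equation}\label{eq:bochner}
\langle D\alpha,D\alpha'\rangle=\E\sum_{j,k}\db_ka_j\,\overline{\db_ka_j'}+\frac\gamma2\,\E\sum_j\sigma(z_j)a_j\overline{a_j'} .
\end{equation}
This holds on the core, and so on the whole domain.

Let $F$ be a smooth symmetric function on $\Ch^n$, and suppose that $\db_jF=0$ unless $z_j$ lies in a compact set $K\not\ni p$. Put $\|F\|_*^2=\E\sum_j|\db_jF|^2$, with lengths taken in the spherical metric. For $\zeta>0$ let
\[
\alpha=\sum_ja_j\mathrm d\bar z_j=(D^2+\zeta)^{-1}\db F .
\]
By the spectral theorem, for every function $G$ in the domain of $D$,
\begin{equation}\label{eq:HS}
\Cov(F,G)=\lim_{\zeta\to0}\langle D^2(D^2+\zeta)^{-1}F,G\rangle=\lim_{\zeta\to0}\langle\alpha,\db G\rangle .
\end{equation}

\subsection{Reduction to one variable}
Freeze the first particle at $z$, and write $\langle u,u'\rangle_z=n\int u\bar u'P\dd A(z_2)\cdots\dd A(z_n)$. Then $\|1\|_z^2=\rho(z)$. Define
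\[
h(z)=\|a_1\|_z,\qquad E(z)=2\|\db_1a_1\|_z^2+2\|\partial_1^Pa_1\|_z^2,\qquad J(z)=\langle a_1,1\rangle_z .
\]

\begin{prop}\label{prop:one}
We have $h\in H^1(\Ch)$, $|\nabla h|^2\le E$ and $|J|\le h\sqrt\rho$. For every Lipschitz function $\theta\ge0$ on $\Ch$,
\begin{equation}\label{eq:master}
\int\big(\theta E+\tfrac12\nabla\theta\cdot\nabla h^2\big)\dd A+\gamma\int\theta h^2\dd\sigma\le4\|F\|_*\|\theta h\|_{L^2(K)} .
\end{equation}
For every smooth positive function $u$,
\begin{equation}\label{eq:dJ}
|\partial(J/u)|^2\le\rho\,u^{-2}\big(E-\nabla h^2\cdot\nabla\log u+h^2|\nabla\log u|^2\big).
\end{equation}
\end{prop}

\begin{proof}
We compute on the core and pass to the closure. The rule
\[
\partial\langle u,u'\rangle_z=\langle\partial_1^Pu,u'\rangle_z+\langle u,\db_1u'\rangle_z
\]
gives $|\nabla h|^2\le E$ and $\partial(J/u)=\langle\partial_1^P(a_1/u),1\rangle_z$. Replacing $a_1$ by $a_1/u$ turns $E$ into the factor multiplying $\rho$ in \eqref{eq:dJ}, so \eqref{eq:dJ} is the Cauchy--Schwarz inequality. The commutation relation gives
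\[
\E\,\partial_1^Pa_1\overline{\partial_1^Pa_1'}=\E\,\db_1a_1\overline{\db_1a_1'}+\tfrac\gamma2\E\,\sigma(z_1)a_1\overline{a_1'} .
\]
In particular $E$ is integrable. Now take $a_j'=\theta(z_j)a_j$ in \eqref{eq:bochner}. The terms with $j\neq k$ are non-negative. By the last identity, four times the real part of the remaining terms is the left side of \eqref{eq:master}. Finally $\langle D\alpha,D\alpha'\rangle=\langle\db F,\alpha'\rangle-\zeta\langle\alpha,\alpha'\rangle$, and $\langle\alpha,\alpha'\rangle\ge0$.
\end{proof}

By \eqref{eq:master}, $h^2$ is subharmonic in any open set which avoids $K$ and on which $\sigma\ge0$. This set may contain $p$. We regard $h$ as a function, $E$ and $\rho$ as densities, and $J\,\mathrm d\bar z$ as a form. Proposition~\ref{prop:one} then holds in every holomorphic chart. All our bounds will be uniform in $\zeta$, which we suppress.

By \eqref{eq:HS}, $\Cov(F,\sum g(z_j))$ is the limit of $\int J\,\overline{\db g}\dd A$. Now let $\sigma_t$ be a family of regular backgrounds of constant mass. If $F$ is real and $g$ is a complex function whose real part is the potential of $\dot\sigma_t$, then
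\begin{equation}\label{eq:response}
\frac{\mathrm d}{\mathrm dt}\E_{\sigma_t}F=-\beta\Re\Cov\Big(F,\sum_jg(z_j)\Big)=-\beta\lim_{\zeta\to0}\Re\int J\,\overline{\db g}\dd A .
\end{equation}

\section{Construction of a wall}\label{s:wall}
Fix a region $\Omega$, a screening sequence $\sigma_N$ and a compact set $K\subset\Omega$. Unless stated otherwise, $F=\exp(-\sum\varphi(z_j))$, where $\varphi\ge0$ is smooth and supported in $K$. Then $\|F\|_*\le C$ by Lemma~\ref{lem:density}.

\subsection{Collars and smoothing}
For each hole $T_i$ choose a \emph{collar}: a conformal embedding into $\Omega$ of the cylinder
\[
\{w=x+iy:\ x\in\R/\Z,\ 0<y<8y_0\},\qquad y_0\le\tfrac18,
\]
which goes around $T_i$ and approaches it as $y\to0$. A Riemann map of $\Ch\setminus T_i$ provides one. Each level curve of $y$ splits the sphere into two Jordan domains. We say that the one containing $T_i$ is \emph{behind} the curve and the other is \emph{in front}. We take the collars so thin that $K$, the other holes and the other collars lie in front, at a positive distance. Write $\oint_yu=\int_0^1u(x+iy)\dd x$ and
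\[
\cQ_N(u)=\int|\nabla u|^2\dd A+\gamma\int u^2\dd\sigma_N .
\]

\begin{lem}\label{lem:smooth}
After changing $\PP_{\sigma_N}$ by an arbitrarily small amount in total variation, we may assume the following for some $\eps=\eps_N\to0$. The measure $\sigma_N$ has bounded density, it lies behind the levels $\eps/2$, its mass behind the $i$-th collar is the original $\sigma_N(T_i)$, and
\begin{equation}\label{eq:opaque}
\oint_yu^2\le Cy\,\cQ_N(u),\qquad\eps\le y\le4y_0,\quad u\in H^1(\Ch).
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be smooth, and let $\tilde u$ be the harmonic function in $\Omega$ with boundary values $u^2$. The function $y\mapsto\oint_y\tilde u$ is affine and non-negative. Harnack's inequality therefore gives $\lim_{y\to0}\oint_yu^2\le C\int u^2\dd\omega$. Also
\begin{equation}\label{eq:holder}
\Big|\Big(\oint_yu^2\Big)^{1/2}-\Big(\oint_{y'}u^2\Big)^{1/2}\Big|\le|y-y'|^{1/2}\|\nabla u\|_2 .
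\end{equation}
So \eqref{eq:opaque} holds for the original $\sigma_N$, with $\eps=\tau_N+1/N$. By \eqref{eq:holder}, it is equivalent to $\int_\eps^{2\eps}\oint_yu^2\dd y\le C\eps^2\cQ_N(u)$.

Average $\sigma_N$ over rotations $\mathsf g$ of the sphere, using a smooth density concentrated near the identity. Apply the last inequality to $u\circ\mathsf g$, and use $\|u\circ\mathsf g-u\|_2\le C\operatorname{dist}(\mathsf g,\mathrm{id})\|\nabla u\|_2$. This shows that it persists for the averaged background. By Jensen's inequality, the new one-particle weight in \eqref{eq:sphere} is at most the average of the old one. Hence the weights converge in $L^1$ as the density concentrates.
\end{proof}

\subsection{The wall}
Let $L$ be large, and put $y_*=e^{-L}$ and $\delta=L^{-3/4}$. In each collar consider the density
\[
V(y)=\begin{cases}\delta y^{-2},&2y_*<y<y_0,\\[2pt]
20\gamma^{-1}(y-y_*)^{-2},&y_*<y\le2y_*,\end{cases}
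\]
extended by zero. Let $r_0$ be the mass of the first part. The \emph{wall of mass $r$} is $\nu_r=V_r(y)\dd x\dd y$, defined as follows. For $r\le r_0$ put $V_r=(r/r_0)V1_{y>2y_*}$ and $\Lambda=1$. For $r\ge r_0$ put
\[
V_r=V1_{y>y_r},\qquad y_r=y_*(1+1/\Lambda),\qquad\Lambda=1+\gamma y_*(r-r_0)/20 .
\]
We borrow the charge for the wall from the layer $\eps<y<2\eps$, whose normalized area measure we denote by $\lambda$. With $i$ labelling the collars, set
\[
\sigma_{N,r}=\sigma_N+\sum_i(\nu_r^i-r\lambda^i).
\]
This background is regular, with $p$ a fixed point of $\Omega$ away from $K$ and the collars. By \eqref{eq:opaque}, for fixed $M$ and large $N$,
\begin{equation}\label{eq:loan}
\gamma M\sum_i\int u^2\dd\lambda^i\le\tfrac12\cQ_N(u).
\end{equation}
In this section constants do not depend on $L$, $M$ or $N$.

\begin{prop}\label{prop:wall}
For all large $L$ and all $M\ge r_0$,
\[
\limsup_{N\to\infty}\big|\E_{\sigma_N}F-\E_{\sigma_{N,M}}F\big|\le CL^{-1/4}.
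\]
\end{prop}

The proof rests on the next lemma. Let $\psi$ solve $\psi''=\gamma V_r\psi$ with $\psi(0)=0$ and $\psi(4y_0)=1$. It is convex, so $\psi(y)/y$ is increasing and $\psi(y)\le Cy$.

\begin{lem}\label{lem:collar}
Consider the background $\sigma_{N,r}$, with $0\le r\le M$ and $N$ large. Let $F$ be any function as in Section~\ref{ss:cov} with $\|F\|_*\le1$. Then $\cQ_N(h)\le C$, and the following hold in each collar.
\begin{enumerate}
\item[(a)] For $2\eps\le y_1\le2y_0$,
\[
\int_\eps^{y_1}\oint_y|J|\dd y\le C\sqrt\Lambda\,\big(\psi(y_1)+\eps^{1/3}\big).
\]
\item[(b)] If $r\le r_0$, $\sqrt\eps\le y_1\le y_0$, and $\mathfrak g$ is holomorphic on the collar with $|\mathfrak g|\le1$, then
\[
\int_{y_1}^{y_0}\Big|\oint_yJ\bar{\mathfrak g}\Big|\frac{\mathrm dy}y\le C\sqrt{\log(1/y_1)} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $\theta=1$ in \eqref{eq:master}. By \eqref{eq:loan}, $\cQ_N(h)\le8\|h\|_2$. By \eqref{eq:opaque} at $y=y_0$ and Poincar\'e's inequality, $\|h\|_2^2\le C\cQ_N(h)$. So $\cQ_N(h)\le C$, and $H(y)=\oint_yh^2$ satisfies $H(y)\le Cy$ for $\eps\le y\le4y_0$.

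Next take $\theta$ to be a function of $y$. On $(2\eps,8y_0)$ we obtain, in the sense of distributions,
\begin{equation}\label{eq:ode}
\tfrac12H''\ge\oint_yE+\gamma V_rH .
\end{equation}
Put $f=\sqrt H$. Since $f'^2\le\oint_yE$, it follows that $f''\ge\gamma V_rf$. (To pass the zeros of $H$, use $\sqrt{H+s}$ and let $s\downarrow0$.) The function $\psi+\sqrt\eps$ is a supersolution of the same equation, so
\begin{equation}\label{eq:f}
f\le C(\psi+\sqrt\eps)\quad\text{on }[\eps,4y_0].
\end{equation}
The layer between $y$ and $2y$ is covered by $O(1/y)$ disks of radius $y/4$. Lemma~\ref{lem:density} applies to their doubles with $m=C\Lambda$, because $\int_\R\log^+(R/|x|)\dd x=2R$. Thus $\varrho(y)=\oint_y\rho$ satisfies
\begin{equation}\label{eq:layer}
\int_y^{2y}\varrho\le C\Lambda/y,\qquad\eps\le y\le2y_0 .
\end{equation}
Since $\oint_y|J|\le f\sqrt\varrho$, part (a) follows by summing over dyadic layers.

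For (b), define $S\ge0$ by
\[
S^2=\oint_yE-\frac{H'}y+\frac H{y^2}.
\]
This is the mean of the bracket in \eqref{eq:dJ} for $u=y$. By \eqref{eq:ode},
\[
(H/y)''\ge2S^2/y .
\]
So $H/y$ is convex, and $0\le H/y\le Cy$ on $[y_1/2,4y_0]$ by \eqref{eq:f}. Its derivative is therefore bounded at $y_1$ and at $2y_0$, which gives
\begin{equation}\label{eq:S}
\int_{y_1}^{2y_0}S^2\,\frac{\mathrm dy}y\le C .
\end{equation}
Put $k(y)=y^{-1}\oint_yJ\bar{\mathfrak g}$. As $\partial\bar{\mathfrak g}=0$, we have $-\frac i2k'=\oint_y\bar{\mathfrak g}\,\partial(J/y)$. Hence $|k'|\le2S\sqrt\varrho/y$ by \eqref{eq:dJ}. By (a), $|k|\le C$ at some point of $[y_0,2y_0]$. Integrating from that point and using Fubini's theorem, we get
\[
\int_{y_1}^{y_0}|k|\dd y\le C+2\int_{y_1}^{2y_0}S\sqrt\varrho\dd y
\le C+2\Big(\int_{y_1}^{2y_0}\frac{S^2}y\Big)^{1/2}\Big(\int_{y_1}^{2y_0}y\varrho\Big)^{1/2}.
\]
Now apply \eqref{eq:S} and \eqref{eq:layer}.
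\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
We use \eqref{eq:response}, with $g$ the real potential of $\partial_r\sigma_{N,r}$. It depends only on $y$ in each collar and is locally constant elsewhere. Moreover $g'(y)=0$ for $y<\eps$, and $|g'(y)|$ is at most $2\pi$ times the mass of $\partial_r\nu_r$ in front of the level $y$. Below, $o(1)$ refers to $N\to\infty$ with $L$ and $M$ fixed.

For $r<r_0$ we have $r_0|g'(y)|\le2\pi\delta/\max(y,2y_*)$, and $g'=0$ for $y>y_0$. Apply Lemma~\ref{lem:collar}(b) above the level $2y_*$, and (a) below it. The total variation of $\E F$ over $0\le r\le r_0$ is then at most
\[
C\delta\sqrt L+C\delta\,\psi(2y_*)/y_*+o(1)\le CL^{-1/4}+o(1).
\]

For $r>r_0$ we have $|g'|\le2\pi1_{(\eps,y_r)}$, so by (a) the derivative is at most $C\sqrt\Lambda\,\psi(y_r)+o(1)$. We estimate $\psi$ in the two parts of the wall. On $(2y_*,y_0)$ the function $u=y\psi'/\psi\ge1$ satisfies $yu'=\gamma\delta-u(u-1)$. Thus $yu'\ge\gamma\delta/2$ whenever $u\le1+\gamma\delta/4$, and so $u\ge1+\gamma\delta/4$ on $[4y_*,y_0]$. It follows that
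\[
\psi(2y_*)\le Cy_*^{1+\gamma\delta/4}=Cy_*e^{-\gamma L^{1/4}/4}.
\]
On $(y_r,2y_*)$, $\psi$ is a linear combination of $(y-y_*)^5$ and $(y-y_*)^{-4}$. Since $\psi'(y_r)\ge0$, we get $\psi(2y_*)\ge\frac49\Lambda^5\psi(y_r)$. Finally $\mathrm dr=20\dd\Lambda/(\gamma y_*)$. The variation over $r_0\le r\le M$ is therefore at most $Ce^{-\gamma L^{1/4}/4}\int_1^\infty\Lambda^{-9/2}\dd\Lambda+o(1)$.
\end{proof}

\section{Surgery behind the wall}
In this section $L$ is fixed, and constants may depend on it. For $\mathbf r=(r_1,\dots,r_l)$ put $\nu_{\mathbf r}=\sum\nu^i_{r_i}$, and let $\mathbf 1=(1,\dots,1)$. Call a signed measure $\sigma'$ with bounded density \emph{stable} if it lies behind the levels $y_*/8$ and
\[
\gamma\int u^2\dd\sigma'\ge-\frac12\int|\nabla u|^2\dd A,\qquad u\in H^1(\Ch).
\]
If $\sigma'$ is stable, then so is $t\sigma'$ for $0\le t\le1$. By \eqref{eq:loan}, $\sigma_N'=\sigma_N-M\sum\lambda^i$ is stable for large $N$. Unless indicated, constants do not depend on $\sigma'$ or $\mathbf r$.

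\subsection{Transmission through a wall}
\begin{lem}\label{lem:agmon}
Suppose that a regular background is the sum of a stable measure, of $\nu_{\mathbf r}$ with all $r_j\ge r_0$, and of a positive measure carried by the collars. If $\mathcal B$ is the domain behind the level $y_{r_i}$ in the $i$-th collar, then
\[
\|h\|_{L^2(\mathcal B)}^2+\int_{\mathcal B}E\dd A\le Cr_i^{-6}.
\]
\end{lem}

\begin{proof}
Let $W=y_*^3(y-y_*)^{-3}$ for $y_{r_i}\le y\le2y_*$ in the $i$-th collar. Extend it by $1$ in front, and by $\Lambda^3\asymp r_i^3$ on $\mathcal B$. Then $|\nabla W|^2\le\frac\gamma2V_{r_i}W^2$. With $\theta=W^2$, the first integrand in \eqref{eq:master} equals
\[
W^2(E-|\nabla h|^2)+|\nabla(Wh)|^2-|\nabla W|^2h^2 .
\]
Using stability, we obtain
\[
\int W^2(E-|\nabla h|^2)\dd A+\frac12\int|\nabla(Wh)|^2\dd A+\frac\gamma2\int(Wh)^2\dd\nu_{\mathbf r}\le C\|Wh\|_2 .
\]
By Poincar\'e's inequality and $\nu_{\mathbf r}\ge\nu_{r_0\mathbf 1}$, the last two terms on the left dominate $c\|Wh\|_2^2$. So all terms are bounded, and we restrict to $\mathcal B$.
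\end{proof}

To use this in \eqref{eq:response}, we need $\db g$ to be supported behind the wall. Let $\varsigma$ be the uniform probability measure on the level curve $3y_*/4$ of a collar. Suppose that a measure of total mass zero lies on or behind this curve. Its potential is harmonic in the Jordan domain in front, so it has a harmonic conjugate there. Add $i$ times this conjugate, cut off between the levels $3y_*/4$ and $y_*$. The result $g$ has the same real part, and $\db g=0$ in front of the level $y_*$. We refer to this step as \emph{completing} the potential.

\subsection{Adding a particle}
\begin{lem}\label{lem:add}
Let $\sigma'$ be stable, and suppose that $\sigma'+\nu_{\mathbf r}$ is a background with all $r_j\ge r_0+2/\beta$. If $\mathbf r'$ is obtained from $\mathbf r$ by adding $1$ to $r_i$, then
\[
\big|\E_{\sigma'+\nu_{\mathbf r}}F-\E_{\sigma'+\nu_{\mathbf r'}}F\big|\le Cr_i^{-5/2}.
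\]
\end{lem}

\begin{proof}
Write $r=r_i$, let $n$ be the number of particles in the first gas, and let $p$ be a point of the $i$-th collar at level $y_*/2$. In each of the two gases, transfer a mass $a$ from the $i$-th wall to an atom at $p$. In the first gas $a$ runs over $[0,2/\beta-1]$, and in the second over $[0,2/\beta)$. Put $\eta=2-\beta a$.

\emph{The two paths meet.} Take $p=\infty$. In the second gas the one-particle weight is $|z|^{-\beta n-2-\eta}(1+O(1/|z|))$ at infinity. Label the particles so that $z_{n+1}$ has the largest modulus. Then $\eta$ times the integral over $z_{n+1}$ of the factors containing it is uniformly bounded and tends to $2\pi$ as $\eta\to0$. The contribution of any bounded set tends to zero. The remaining factors are dominated by $C\prod_{j\le n}(1+|z_j|)^{-2-\beta}$. By dominated convergence, one particle escapes to $p$, and the law of the others converges to the endpoint of the first path. It thus suffices to prove, on both paths, that
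\begin{equation}\label{eq:da}
|\partial_a\E F|\le Cr^{-5/2}\eta^{-3/4}.
\end{equation}

\emph{Proof of \eqref{eq:da}.} Let $r'=r+O(1)$ be the current mass of the wall, and let $\varsigma'$ be the uniform probability measure on the level curve $y_{r'}$. The derivative of the background is $(\delta_p-\varsigma)+(\varsigma-\varsigma')$. The potential of the second term is a function of $y$, with bounded derivative supported between the two curves. Complete the potential of the first term in front, and in the same way behind the level $y_*/2$. This gives $g$ such that $\db g$ is supported in
\[
\mathcal A=\{y_*/4\le y\le y_{r'}\},\qquad\text{with}\quad|\db g|\le C/|w-p| .
\]
By Lemma~\ref{lem:density}, $\E\,\cN(\mathcal A)\le C(r+|\log\eta|)\le Cr\eta^{-1/2}$. Let $B=\{|w-p|<y_*/8\}$. Lemma~\ref{lem:agmon} and the Cauchy--Schwarz inequality bound $\int_{\mathcal A\setminus B}h\sqrt\rho\,|\db g|$ by $Cr^{-5/2}\eta^{-1/4}$.

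On $B$ we have $h\le Cr^{-3}$, because $h^2$ is subharmonic on $2B$. Rescale $B$ to the unit disk. There $\rho=|w|^{\eta-2}u(w)$ with $u$ subharmonic, so the mean $\bar u(t)$ of $u$ over $|w|=t$ is increasing. Hence $\bar u(t)(1-t^\eta)/\eta\le\E\,\cN(B)$, and
\[
\int_B\frac{\sqrt\rho}{|w|}\dd A\le2\pi\sqrt{\eta\,\E\,\cN(B)}\int_0^1\frac{t^{\eta/2-1}\dd t}{\sqrt{1-t^\eta}}
=2\pi^2\sqrt{\frac{\E\,\cN(B)}\eta}\le Cr^{1/2}\eta^{-3/4}.
\]
Now \eqref{eq:response} gives \eqref{eq:da}.
\end{proof}

\subsection{Removing the original background}
\begin{lem}\label{lem:remove}
Let $\sigma'$ be stable, with mass $s_i$ behind the $i$-th collar and with $\sum s_i\in4/\beta+\Z$. As $R\to\infty$ through the integers,
\[
\E_{\sigma'+\nu_{R\mathbf 1}}F-\E_{\nu_{R\mathbf 1+\mathbf s}}F\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Here constants may depend on $\sigma'$. Interpolate linearly between the two backgrounds. Lemma~\ref{lem:agmon} applies throughout, with walls of masses $R_i=\min(R,R+s_i)$. If $\sigma'_i$ is the part of $\sigma'$ behind the $i$-th collar, the derivative of the background is
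\[
\sum_i(\nu^i_{R+s_i}-\nu^i_R-s_i\varsigma^i)+\sum_i(s_i\varsigma^i-\sigma'_i).
\]
The first terms have potentials depending only on $y$. Complete the potentials of the second terms. Then $\db g$ is bounded independently of $R$ and is supported behind the levels $y_{R_i}$. There are $O(R)$ particles, so $\int h\sqrt\rho\,|\db g|\le CR^{-3}R^{1/2}$.
\end{proof}

\subsection{Changing the conformal embedding}
\begin{lem}\label{lem:conformal}
Let $\phi$ be a conformal map on $\Omega$, and let $\nu_{\mathbf r}$ be a background with $r_0\le M\le r_i\le M+1$ for all $i$. Then
\[
\big|\E_{\nu_{\mathbf r}}F-\E_{\phi_*\nu_{\mathbf r}}[F\circ\phi^{-1}]\big|\le C_\phi M^{-5/2}.
\]
\end{lem}

\begin{proof}
Take $\infty\in T_1$, and let $\Omega_0$ be the domain in front of all the levels $y_*/4$. Extend $\phi|_{\Omega_0}$ to a diffeomorphism of the sphere, with Beltrami coefficient $k$. By the Ahlfors--Bers theorem \cite{AB}, the quasiconformal maps $\phi_t$ with coefficient $tk$ that fix $0,1,\infty$ depend holomorphically on $t$ for $|t|<1/\|k\|_\infty$. They are conformal on $\Omega_0$, $\phi_0$ is the identity, and $\phi_1=\phi$ on $\Omega_0$ up to a M\"obius map.

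For $0\le t\le1$ put $\sigma=(\phi_t)_*\nu_{\mathbf r}$ and $F_t=F\circ\phi_t^{-1}$. Let $v$ be the vector field $\dot\phi_t\circ\phi_t^{-1}$, cut off between the images of the levels $y_*/2$ and $y_*$. Then $\partial_tU^\sigma=-\Re g$, where
\[
g(z)=\int\frac{v(w)}{z-w}\dd\sigma(w),\qquad\db g=\pi v\sigma .
\]
With $\mathbf v=\sum v(z_j)\mathrm d\bar z_j$, we have
\[
\partial_t\E_\sigma F_t=-2\Re\langle\db F_t,\mathbf v\rangle+\beta\Re\Cov\Big(F_t,\sum g(z_j)\Big).
\]
The form $\mathbf v$ lies in the domain of $D$, since $\db\mathbf v=0$ and $\db^*\mathbf v$ is bounded. Test the equation $(D^2+\zeta)\alpha=\db F_t$ against it. By \eqref{eq:bochner},
\[
\langle\db F_t,\mathbf v\rangle=\E\sum_j\db_ja_j\,\overline{\db v(z_j)}+\frac\beta2\int J\,\overline{\db g}\dd A+\zeta\langle\alpha,\mathbf v\rangle .
\]
The last term tends to zero with $\zeta$, because $\|h\|_2$ stays bounded. The middle term cancels the covariance above. Therefore $|\partial_t\E_\sigma F_t|$ is at most $C\sqrt M\,(\int_{\operatorname{supp}\db v}E)^{1/2}$. The proof of Lemma~\ref{lem:agmon} applies in the image collars, uniformly in $t$, and it bounds this by $CM^{-5/2}$.
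\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:general}}
Represent $Q_i$ by $q_i\in[0,1)$, and choose $q_i^N\equiv\sigma_N(T_i)$ modulo $1$ with $q_i^N\to q_i$. Fix $L$ and then a large integer $M$. For large $N$, consider the chain of backgrounds
\[
\sigma_N\ \to\ \sigma_N'+\nu_{M\mathbf 1}\ \to\ \sigma_N'+\nu_{R\mathbf 1}\ \to\ \nu_{R\mathbf 1+\mathbf s}\ \to\ \nu_{M\mathbf 1+\mathbf q^N},
\]
where $s_i=\sigma_N(T_i)-M$ and $R$ is a large integer.

The first arrow changes $\E F$ by at most $CL^{-1/4}+o(1)$, by Proposition~\ref{prop:wall}. The second and fourth change it by at most $C_LM^{-3/2}$, uniformly in $R$ and $N$, by repeated use of Lemma~\ref{lem:add}. The change in the third tends to zero as $R\to\infty$ with $N$ fixed, by Lemma~\ref{lem:remove}. The last gas eventually has a fixed number of particles, and its law is continuous in $\mathbf q^N$. Consequently
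\begin{equation}\label{eq:final}
\limsup_{N\to\infty}\big|\E_{\sigma_N}F-\E_{\nu_{M\mathbf 1+\mathbf q}}F\big|\le CL^{-1/4}+C_LM^{-3/2}.
\end{equation}
The right side is arbitrarily small if we choose $L$ and then $M$ large. The comparison gas involves neither $N$ nor $\sigma_N$. So the Laplace functionals $\E_{\sigma_N}F$ converge, to a limit which depends only on $\beta$, $\Omega$, $\mathbf Q$ and $F$. Together with tightness, this proves convergence in law.

Every pair $(\Omega,\mathbf Q)$ occurs, since we may take $\sigma_N$ to be a combination of the measures $\omega|_{T_i}$ with large coefficients. For the last assertion, apply \eqref{eq:final} in $\Omega'$, using the images of the collars under $\phi$. Then compare the two wall gases by Lemma~\ref{lem:conformal}. \qed

\subsection{Proof of Theorem~\ref{thm:simple}}
If $l=1$, then $\sigma_N(T_1)\equiv4/\beta$ for all $N$. Theorem~\ref{thm:general} thus gives the convergence and the invariance. The intensity of $\Pi_\beta$ must be $c(1-|z|^2)^{-2}$ for some $c\ge0$, and it remains to find $c$. We take $\Omega=\D$ and $\sigma_N$ uniform on $\{1<|z|<2\}$. No smoothing is needed, and Lemma~\ref{lem:collar} applies with $r=0$.

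\subsubsection*{The limit is not empty}
Let $f$ be smooth with $f(z)=1/z$ for $|z|\ge\frac12$. Put $F=\sum f(z_j)$ and $K=\{|z|\le\frac12\}$. By \eqref{eq:HS} and Lemma~\ref{lem:collar},
\[
\Var F\le C\|F\|_*^2\le C\,\E\,\cN(K).
\]
Take $v\in C_c^\infty(\C)$ with $v=z^2$ for $|z|\le3$, and put $\mathbf v=\sum v(z_j)\mathrm d\bar z_j$. By Lemma~\ref{lem:density}, on average only $O(1)$ particles lie outside $\{\frac12<|z|<3\}$. Hence $\langle\db\bar F,\mathbf v\rangle=-N+O(1)$. On the other hand, \eqref{eq:bochner} gives $\|D\mathbf v\|\le CN$, so
\[
|\langle\db\bar F,\mathbf v\rangle|=|\langle\bar F-\E\bar F,D\mathbf v\rangle|\le CN\sqrt{\Var F}.
\]
Thus $\E\,\cN(K)$ is bounded below, and $c>0$.

\subsubsection*{The value of $c$}
Let $v\in C_c^\infty(\D)$. The potential of $\sigma_N$ is constant in $\D$, so integration by parts gives the Ward identity
\begin{equation}\label{eq:ward}
\int\partial v\,\rho+\frac\beta2\iint\frac{v(z)}{z-w}\big(\rho(z)\rho(w)+\rho^T(z,w)\big)=0,
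\end{equation}
where $\rho^T=\rho_2-\rho\otimes\rho$. The correlation functions are locally bounded, and they converge weakly to those of $\Pi_\beta$. By rotational symmetry,
\[
\int\frac{\rho(w)}{z-w}\dd A(w)=\frac1z\int_{|w|<|z|}\rho\longrightarrow\frac{\pi c\,\bar z}{1-|z|^2}.
\]

To treat $\rho^T$, let $u=(z-w)/(1-\bar zw)$. Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $L$ put $\chi(z,w)=\chi_0(-L^{-1}\log(1-|u|^2))$ for $|w|<1$, and $\chi=0$ otherwise. Then
\[
\frac1{z-w}=\chi\,\frac{1-|u|^2}{(1-|z|^2)u}+B_1+B_2,\qquad
B_1=\frac{1-\chi}{z-w},\quad B_2=-\frac{\chi\bar w}{1-z\bar w}.
\]
The first term has compact support and mean zero on hyperbolic circles about $z$. Its contribution vanishes as $N\to\infty$, by the invariance of $\Pi_\beta$. For $B=B_1+B_2$ we have
\[
\iint vB\rho^T=\mathcal C(vB)+\int\frac{v(z)\bar z}{1-|z|^2}\,\rho,\qquad
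\mathcal C(G):=\E\sum_{j,k}G(z_j,z_k)-\iint G\,\rho\otimes\rho .
\]

We claim that $\limsup_N|\mathcal C(vB)|\le CL^{-1/2}$. Expand $vB_1$ and $\overline{vB_2}$ in real Fourier series in $z$, multiplied by a fixed real cutoff equal to $1$ on the support of $v$. This writes $\mathcal C(vB_1)$ and $\mathcal C(\overline{vB_2})$ as sums of terms $\overline{\Cov(F_k,\sum g_k(z_j))}$. Here $F_k$ is a real linear statistic supported in a fixed compact subset of $\D$, with $\|F_k\|_*\le C(1+|k|)$.

The $\db$-derivatives of $B_1$ and $\bar B_2$ in $w$ are $\db\chi$ times functions that are bounded and holomorphic in the collar. In the collar coordinate, $-\log(1-|u|^2)$ is $\log(1/y)$ plus a function with bounded derivatives. Hence
\[
\db\chi=-\frac i{2Ly}\,\chi_0'\Big(\frac{\log(1/y)}L\Big)+O\Big(\frac1{L^2y}\Big),
\]
and both terms are supported in $C^{-1}e^{-2L}\le y\le Ce^{-L}$. The same holds after differentiation in $z$. So $\db g_k$ has the same structure, with bounds that decay faster than any power of $k$. In $\int J\,\overline{\db g_k}$, the main term contributes $O(L^{-1/2})$ by Lemma~\ref{lem:collar}(b). The error contributes $O(L^{-1})$, by part (a) applied in each of $O(L)$ dyadic layers. Summing over $k$ proves the claim.

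Let $N\to\infty$ and then $L\to\infty$ in \eqref{eq:ward}. The limiting intensity satisfies $\partial\rho=2\bar z\rho/(1-|z|^2)$, so
\[
\Big(\frac\beta2(\pi c+1)-2\Big)\int\frac{v(z)\bar z}{1-|z|^2}\,\rho=0
\]
for all $v$. Since $c>0$, we conclude that $\pi c=4/\beta-1$. \qed

\subsection{Proof of Theorem~\ref{thm:indep}}
Apply Lemma~\ref{lem:smooth} to all the regions at once. Let $F=\exp(-\sum\varphi(z_j))$ and $G=\exp(-\sum\varphi'(z_j))$, where $\varphi\ge0$ is supported in the first region and $\varphi'\ge0$ in a compact subset $K'$ of the union of the others. By \eqref{eq:HS} and Lemma~\ref{lem:density}, $|\Cov(F,G)|\le C\sup_\zeta\|h\|_{L^2(K')}$.

In each of the other regions $h^2$ is subharmonic. By \eqref{eq:opaque} and $\cQ_N(h)\le C$, we have $\oint_\eps h^2\le C\eps$ in its collars. Consider the domain in front of these level curves. Its Green function with pole in $K'$ is at most $C(y-\eps)$ in the collars, so its harmonic measure is at most $C\dd x$. Hence $h^2\le C\eps_N$ on $K'$, and $\Cov(F,G)\to0$. By induction, the limiting Laplace functional factorizes. \qed

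\section{Absence of outliers at low temperature}
We now prove Theorem~\ref{thm:none}. After a M\"obius map, $\Omega$ is bounded. Fix distinct points $z_0,z_1\in\Omega$. Let $\E^!$ denote the expectation for the remaining particles, given a particle at $z_0$, or given particles at both $z_0$ and $z_1$. Conditioning only multiplies the spherical reference measure by a fixed density. So the large deviation principle for Coulomb gases \cite{Ha,GZ} still shows that the empirical measure converges in probability to $\mu$.

Write $\cE(\xi,\xi')=-\iint\log|z-w|\dd\xi\dd\xi'$ and $\cE(\xi)=\cE(\xi,\xi)$. Let $\omega_z$ be the harmonic measure of $\Omega$ at $z$.

\begin{lem}\label{lem:transport}
For $z\in\Omega$ let $Y=\sum_j\log|(z-w_j)/(z_0-w_j)|$, summed over the remaining particles $w_j$. Then
\[
\liminf_{N\to\infty}\big(\log\E^!e^{\beta Y}-\beta\E^!Y\big)\ge\frac\beta2\,\cE(\omega_z-\omega_{z_0}).
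\]
\end{lem}

\begin{proof}
Put $\xi=\omega_z-\omega_{z_0}$. Let $X$ be a smooth vector field, tangent to $\partial\Omega$ and supported near it, with flow $\mathsf T_t$. Put $\dot\mu=-\operatorname{div}(X\mu)$. Let $e^{\ell(t)}$ be the pullback by $\mathsf T_t$ of the density of the remaining particles. A change of variables and Jensen's inequality give
\[
\log\E^!e^{\beta Y}\ge\beta\,\E^![Y\circ\mathsf T_{1/N}]+\E^![\ell(1/N)-\ell(0)].
\]
We have $\E^![Y\circ\mathsf T_{1/N}-Y]\to-\cE(\xi,\dot\mu)$, because $\log|z-w|=U^{\omega_z}(w)$ for $w\notin\Omega$.

Near $\partial\Omega$, the potential $U^\mu$ is continuous and smooth up to the curve from both sides. As $X$ is tangent to the curve, the $t$-derivatives of $U^\mu\circ\mathsf T_t$ are bounded and continuous. Those of $\log|\mathsf T_tw-\mathsf T_tw'|$ are bounded, and continuous off the diagonal. Thus $\ell'''=O(N^2)$, and
\[
N^{-2}\,\E^!\ell''(0)\longrightarrow-\frac\beta2\,\partial_t^2\big|_{t=0}\,\cE\big((\mathsf T_t)_*\mu-\mu\big)=-\beta\cE(\dot\mu).
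\]
Also $\E^!\ell'(0)=0$, since $e^{\ell(t)}$ is a probability density. The lower limit in the lemma is therefore at least $-\beta\cE(\xi,\dot\mu)-\frac\beta2\cE(\dot\mu)$.

It remains to approximate $-\xi$ by $\dot\mu$ in energy. Since $\xi$ is smooth on $\partial\Omega$ and has mass zero, $\xi=\operatorname{div}(X_0\dd s)$ for a smooth tangent field $X_0$. If $u_1>0$, take $X=X_0/u_1$ on $\partial\Omega$, and extend it boundedly to a thin neighbourhood. The error is $\operatorname{div}(Xu_21_{\Omega^c})$, whose energy is at most $2\pi\|Xu_2\|_2^2$ and so is small. If $u_2>0$, push $X_0\dd s$ slightly into the exterior, mollify it, and divide by $u_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:none}]
Let $\psi:\Omega\to\D$ be conformal with $\psi(z_0)=0$. The formula for the Green function of $\Omega$ shows that $\cE(\omega_z-\omega_{z_0})$ equals $-\log(1-|\psi(z)|^2)$ plus a harmonic function of $z$ that vanishes at $z_0$. The ratio $\rho(z)/\rho(z_0)$ equals $\E^!e^{\beta Y}$ times the exponential of another such harmonic function. The same is true of $\rho_2(z_1,z)/\rho_2(z_1,z_0)$, with the extra factor $|(z-z_1)/(z_0-z_1)|^\beta$.

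Transfer everything to $\D$, and let $\mathcal M_t$ denote the mean over $|z|=t$. Take the mean of the logarithms of these ratios. We use Jensen's formula for $\E^!Y$, and Lemma~\ref{lem:transport} with Fatou's lemma for the non-negative remainder. Since $\beta\ge4$, we obtain for each $t<1$
\begin{align}
\mathcal M_t\rho&\ge\frac{(1-o(1))\rho(0)}{(1-t^2)^2}\exp\Big(\frac\beta{\rho(0)}\int\log^+\frac t{|w|}\,\rho_2(0,w)\dd A(w)\Big),\label{eq:k0}\\
\mathcal M_t\rho_2(z_1,\cdot)&\ge\frac{(1-o(1))\rho_2(z_1,0)}{(1-t^2)^2}.\label{eq:k1}
\end{align}
Recall that $\mathcal M_t\rho\le C(1-t^2)^{-2}$. Since $x\log(C/x)$ is bounded above, \eqref{eq:k0} shows that the integral in its exponent has upper limit at most $C$, for every $t$. Apply this with $z_1$ as the base point. We get
\[
\limsup_{N\to\infty}\int_{|w|<s}(1-|w|)\rho_2(z_1,w)\dd A(w)\le C(z_1)\qquad\text{for all }s<1 .
\]
As $\int_0^1(1-t)^{-1}\dd t=\infty$, this and \eqref{eq:k1} force $\rho_2(z_1,0)\to0$. The two points were arbitrary, and $\rho_2$ is locally bounded. So $\cN=\cN(\D(0,s))$ satisfies $\E\cN\le1+\E[\cN(\cN-1)]=1+o(1)$. Integrating \eqref{eq:k0} over $t<s$ and letting $s\to1$, we find that $\rho(0)\to0$. Thus $\rho\to0$ pointwise, and bounded convergence completes the proof.
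\end{proof}

\appendix
\section{Self-adjointness at collisions}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:esa}]
The potential $U^\sigma$ is $C^1$ with bounded gradient. Conjugation by $e^{-\beta\sum U^\sigma(z_j)/2}$ therefore reduces us, up to a bounded symmetric perturbation, to the weight $P=|\mathcal V|^\beta$. We must show that an invariant form $\xi\in L^2(P)$ with $D\xi=\pm i\xi$ off $Z$ vanishes.

Locally off $Z$, multiplication by a branch of $\mathcal V^{\beta/2}$ turns $D$ into the unweighted operator, whose square is $-\frac14\Delta$. So $\tilde\xi=\mathcal V^{\beta/2}\xi$ satisfies $\Delta\tilde\xi=4\tilde\xi$, and $u=|\tilde\xi|\in L^2(\C^n)$ is subharmonic off $Z$. It suffices to show that $u$ is subharmonic on $\C^n$, since the sub-mean inequality on large balls then gives $u=0$.

If $\beta=2$, then $\tilde\xi$ is single-valued. A first-order equation for an $L^2$ function extends across the real codimension two set $Z$, by a cutoff argument, and we are done. So let $\beta<2$.

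Consider a point of $Z$ at which only $z_1$ and $z_2$ coincide. Use unitary coordinates $(z,x)$ with $z=(z_1-z_2)/\sqrt2$. Near this point $\mathcal V/z$ is zero-free and even in $z$. Multiplying by its $\beta/2$-th power, we may assume that the weight is $|z|^\beta$. Write $\xi=\xi_0+\mathrm d\bar z\wedge\xi_1$. By invariance under the transposition, $\xi_0$ is even in $z$ and $\xi_1$ is odd.

Mollify $\xi$ in $x$, which preserves the equation. The equation now shows that $\db_z\xi_0$ and $|z|^{-\beta}\partial_z(|z|^\beta\xi_1)$ belong locally to $L^2(|z|^\beta)$. Cut off in $z$ away from the origin, and expand $|z|^{\beta/2}\xi_0$ and $|z|^{\beta/2}\xi_1$ as $\sum f_k(r,x)e^{ik\vartheta}$, where $z=re^{i\vartheta}$. Both $f_k$ and $\partial_rf_k-\nu f_k/r$ lie in $L^2(r\dd r)$, where
\[
\nu=k+\tfrac\beta2\quad(k\text{ even})\ \text{ for }\xi_0,\qquad
\nu=-k-\tfrac\beta2\quad(k\text{ odd})\ \text{ for }\xi_1 .
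\]
Because $0<\beta<2$, none of these values lies in $[-1,0]$. Hardy's inequality
\[
\|f_k/r\|_{L^2(r\,\mathrm dr)}\le|\nu|^{-1}\|\partial_rf_k-\nu f_k/r\|_{L^2(r\,\mathrm dr)}
\]
therefore holds. For $\nu>0$, solve the differential equation inward from large $r$. For $\nu<-1$, solve it outward from $0$, noting that the homogeneous solution $r^\nu$ is not square integrable there.

Thus the modulus $u'=|z|^{\beta/2}|\xi|$ of the mollified form satisfies $u'/|z|\in L^2_{\rm loc}$. In particular $s^{-2}\int_{|z|<s}u'\to0$ locally as $s\to0$. Testing against cutoffs at distance $s$ shows that $u'$ is subharmonic across $z=0$. Removing the mollification, we get the same for $u$.

What remains of $Z$ is a finite union $Z'$ of subspaces of real codimension four. Locally, its $s$-neighbourhood $Z'_s$ has volume $O(s^4)$. A cutoff at distance $s$ from $Z'$ thus produces an error of at most
\[
Cs^{-2}\int_{Z'_s}u\le C\|u\|_{L^2(Z'_s)}\longrightarrow0 .
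\]
Hence $u$ is subharmonic on $\C^n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem{AB} L.~Ahlfors and L.~Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960).
\bibitem{AKM} Y.~Ameur, N.-G.~Kang and N.~Makarov, Rescaling Ward identities in the random normal matrix model, \emph{Constr. Approx.} 50 (2019).
\bibitem{Be} R.~J.~Berman, Sharp deviation inequalities for the 2D Coulomb gas and quantum Hall states, I, arXiv:1906.08529.
\bibitem{BL} J.~Boursier and T.~Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{BG} R.~Butez and D.~Garc\'ia-Zelada, Extremal particles of two-dimensional Coulomb gases and random polynomials on a positive background, \emph{Ann. Appl. Probab.} 32 (2022).
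\bibitem{BGNW} R.~Butez, D.~Garc\'ia-Zelada, A.~Nishry and A.~Wennman, Universality of outliers in weakly confined Coulomb-type systems, arXiv:2104.03959.
\bibitem{Ch} D.~Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.
\bibitem{CGJ} D.~Chafa\"i, D.~Garc\'ia-Zelada and P.~Jung, Macroscopic and edge behavior of a planar jellium, \emph{J. Math. Phys.} 61 (2020).
\bibitem{GZ} D.~Garc\'ia-Zelada, A large deviation principle for empirical measures on Polish spaces: application to singular Gibbs measures, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{Ha} A.~Hardy, A note on large deviations for 2D Coulomb gas with weakly confining potential, \emph{Electron. Commun. Probab.} 17 (2012).
\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).
\bibitem{Ho} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} 113 (1965).
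\bibitem{JT} B.~Jancovici and G.~T\'ellez, Two-dimensional Coulomb systems on a surface of constant negative curvature, \emph{J. Stat. Phys.} 91 (1998).
\bibitem{LS} T.~Lebl\'e and S.~Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{LuS} D.~Lundholm and J.~P.~Solovej, Hardy and Lieb--Thirring inequalities for anyons, \emph{Comm. Math. Phys.} 322 (2013).
\bibitem{PV} Y.~Peres and B.~Vir\'ag, Zeros of the i.i.d.\ Gaussian power series: a conformally invariant determinantal process, \emph{Acta Math.} 194 (2005).
\bibitem{SY} C.~D.~Sinclair and M.~L.~Yattselev, Universality for ensembles of matrices with potential theoretic weights on domains with smooth boundary, \emph{J. Approx. Theory} 164 (2012).
\bibitem{Th} E.~Thoma, Overcrowding and separation estimates for the Coulomb gas, arXiv:2210.05902.
\bibitem{ZW} A.~Zabrodin and P.~Wiegmann, Large-$N$ expansion for the 2D Dyson gas, \emph{J. Phys. A} 39 (2006).
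\end{thebibliography}

\end{document}
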